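\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\F}{\mathbb F}
\newcommand{\e}{\varepsilon}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The Hausdorff dimension of intersections under rigid motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A,B\subset\Rn$, $n\ge2$, be Borel sets and let $0<u<\dim A+\dim B-n$. We show that for almost every $g\in O(n)$ the set of $z$ with $\dim A\cap(g(B)+z)\ge u$ has positive Lebesgue measure. The exceptional $g$ form a set of dimension strictly less than $n(n-1)/2$. This proves Mattila's intersection conjecture in all dimensions. The main step is a power decay estimate in $L^1$ for the high frequencies of the convolution of a Frostman measure with a randomly rotated one.
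\end{abstract}
\maketitle

\section{Introduction}

Throughout, $n\ge2$ and $\theta_n$ is the Haar probability measure on the orthogonal group $O(n)$. Lebesgue measure, Hausdorff measure and Hausdorff dimension are written $\mathcal L^n$, $\mathcal H^s$ and $\dim$. Our main result is the following.

\begin{thm}\label{main}
Suppose that $s+t>n$ and that $A,B\subset\Rn$ are Borel sets with $\mathcal H^s(A)>0$ and $\mathcal H^t(B)>0$. Then for $\theta_n$ almost all $g\in O(n)$,
\begin{equation}\label{int}
\mathcal L^n(\{z\in\Rn:\dim A\cap(g(B)+z)\ge s+t-n\})>0.
\end{equation}
If $s+t-n$ is replaced in \eqref{int} by a number $0<u<s+t-n$, then the set $E$ of exceptional $g$ satisfies
$$\dim E\le n(n-1)/2-\e,\qquad \e=\e(n,s,t,u)>0.$$
\end{thm}

Mattila \cite{M2} proved \eqref{int} under the additional assumption $\max\{s,t\}>(n+1)/2$. He conjectured that $s+t>n$ suffices, see \cite{M4} and \cite{M6}, and in \cite{M4} he estimated the exceptional set when $s+t>n+1$. With dilations allowed, the result goes back to Kahane \cite{K} and Mattila \cite{M1}. For rigid motions, the spherical average estimates of Wolff and of Du and Zhang give the sufficient condition $s+(n-1)t/n>n$, see \cite{M5} and \cite{M7}.

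In the plane, Pham, Shen and Tran \cite{PST} recently showed that $A-g(B)$ has full dimension for almost all $g$ when $s+t\ge2$. They obtained positive measure when $s,t>(\sqrt{13}-1)/2$. Note that positive measure of $A-g(B)$ only says that the intersections in \eqref{int} are non-empty.

For $e=(x,y)\in\Rn\times\Rn$ put $\pi_ge=x-gy$, and let $\mu*_g\nu$ be the image of $\mu\times\nu$ under $\pi_g$. Fix a Schwartz function $\psi$ with $\spt\widehat\psi\subset\{1/2\le|\xi|\le2\}$ and $\sum_k\widehat\psi(2^{-k}\xi)=1$ for $\xi\neq0$. Set $\psi_R(x)=R^n\psi(Rx)$. Theorem \ref{main} follows from the next estimate.

\begin{thm}\label{decay}
Let $s+t>n$. There are $0<\e<1$ and $C$ with the following property. If $\mu$ and $\nu$ are Borel measures on the unit ball of $\Rn$ with $\mu(B(x,r))\le r^s$ and $\nu(B(x,r))\le r^t$ for all balls, then
\begin{equation}\label{dec}
\int\|\psi_R*(\mu*_g\nu)\|_{L^1}\,d\theta_ng\le CR^{-\e}\quad\text{for }R\ge1.
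\end{equation}
Moreover, $\mu*_g\nu$ is absolutely continuous for all $g$ outside a set of dimension at most $n(n-1)/2-\e/4$.
\end{thm}

The proof of \eqref{dec} is by contradiction. In Section \ref{sdim} we prove a sharp discretized dimension estimate for the maps $\pi_g$. For every $n$ it is derived from the three-dimensional Kakeya theorem of Wang and Zahl \cite{WZ}. In Section \ref{slines} we use it to show that, in a counterexample, typical fibres of $\pi_g$ lie on lines.

Such fibres do occur when $\mu\times\nu$ lives on a product of planes of total dimension $n+1$. If this holds to precision nearly $R^{-1/2}$, decoupling gives a contradiction. In Section \ref{srigid} we show, using Ren's radial projection theorem \cite{R}, that collinear fibres force concentration near such a product, and that the precision can always be improved.

\section{Preliminaries}\label{sprel}

We write $M\lesssim N$ if $M\le CN$ for a constant $C$. We shall consider sequences of objects attached to scales $R=R_j\to\infty$, and the index $j$ is suppressed. We fix a free ultrafilter on $\mathbb N$. Limits are taken along it, and statements need only hold for a set of $j$ belonging to it. The notation $M\lessapprox N$ means $M\le R^{o(1)}N$.

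\subsection*{Complexity}
To keep track of pigeonholing we use Hrushovski's coarse dimension \cite{H}. It obeys the same rules as entropy and as Kolmogorov complexity, which has been used for projection problems in \cite{LS}.

A \emph{variable} is a sequence of integer vectors of fixed length and of size $R^{O(1)}$. A point $p$ of a Euclidean ball, of $O(n)$ or of a Grassmannian is viewed as a variable by rounding it to an $R^{-1}$-net. Its rounding to precision $R^{-a}$ is denoted by $p_a$.

Fix some \emph{data} $D_j$, such as the measures in a counterexample. A set is \emph{definable from} $Y$ if it is produced from $R_j,D_j,Y_j$ by a single first order formula, independent of $j$. The formulas refer to a fixed well-ordered structure containing all our objects, for instance $V_{\omega+\omega}$. What matters is that there are countably many formulas, and that every construction below, including its choices, is given by one. Set
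$$K(X|Y)=\inf\{\lim\log_R\#\Sigma:\ X\in\Sigma,\ \Sigma\text{ definable from }Y\}$$
and $I(X;X'|Y)=K(X|Y)-K(X|X',Y)$. We say that $Y$ \emph{determines} $X$ if $K(X|Y)=0$.

Working \emph{over} $Y$ means adjoining $Y$ to the data. Adjoining a variable of complexity zero, such as a dyadic scale, changes nothing, and we do so freely. We use the following facts.

\begin{itemize}
\item[(K1)] $K(X,X'|Y)=K(X|Y)+K(X'|X,Y)$. Hence $I$ is symmetric and satisfies the chain rule.
\item[(K2)] Call $X'$ a \emph{copy of $X$ over $Y$} if $(X',Y)$ and $(X,Y)$ satisfy the same formulas. Copies have the same complexities and geometric relations, and any other variable can be copied along with $X$. For each $Z$ there is a copy with $I(X';Z|Y)=0$. We call the copy \emph{independent} if $Z$ lists all variables introduced so far. If an independent copy $p'$ of $p$ over $Y$ satisfies $|p-p'|\lessapprox R^{-a}$, then $K(p_a|Y)=0$.
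\item[(K3)] If countably many lower bounds for complexities, together with inequalities $\lessapprox$, can be satisfied with arbitrarily small errors in the exponents, then they can be satisfied exactly.
\item[(K4)] Let $m$ be a measure of mass $\lesssim1$ on the values of a variable, definable from $Y$. Given $Z$, each set of measure $\gtrapprox1$ contains an $X$ with $K(X|Y,Z)=K(X|Y)=-\lim\log_Rm(X)$.
\end{itemize}

In (K1), one inequality follows by composing definable sets. For the other, count the values of $X$ over which a given definable set has a large fibre.

Each of (K2)--(K4) asks for a variable satisfying countably many conditions. By a diagonal argument it is enough to satisfy finitely many. For (K2), a definable set containing $X$ has $\gtrapprox R^{K(X|Y)}$ elements, so finitely many sets of smaller exponent cannot cover it. For (K4), there are $\lesssim R^k$ atoms of mass at least $R^{-k}$, while $R^{k-\e}$ atoms of mass at most $R^{-k}$ have negligible total mass.

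A point $p$ of a manifold is \emph{generic over} $Y$ if $K(p|Y)$ equals the dimension of the manifold. It then avoids every union of $R^{-1}$-cells which is definable from $Y$ and has measure at most $R^{-\e}$. By (K4), each set of measure $\gtrapprox1$ contains a generic point.

\subsection*{The subspaces $L_g$}
Equip $\R^{2n}$ with the form $\langle(x,y),(x',y')\rangle=x\cdot x'-y\cdot y'$. The subspace $L_g=\ker\pi_g$ is its own orthogonal complement for this form. For a unit vector $v$,
\begin{equation}\label{trans}
\theta_n(\{g:\dist(v,L_g)<\rho\})\lesssim\rho^{n-1},
\end{equation}
and this set is empty unless $|\langle v,v\rangle|\lesssim\rho$.

\begin{lm}\label{angle}
Let $\Sigma\subset\R^{2n}$ be a subspace. Suppose that $\dim\Sigma<n$, or that $\dim\Sigma=n$ and $\Sigma$ contains a unit vector $v$ with $|\langle v,v\rangle|\ge1/2$. Then the $g$ for which some unit vector of $\Sigma$ is within $\rho$ of $L_g$ have measure $\lesssim\rho^{1/2}$.
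\end{lm}
\begin{proof}
The unit vectors of $\Sigma$ with $|\langle v,v\rangle|\lesssim\rho$ can be covered by $\lesssim\rho^{1/2-(n-1)}$ balls of radius $\rho$. Apply \eqref{trans}.
\end{proof}

The lemma applies to every product $V\times V'$ of dimension at most $n$. Next let $\dim U=n+1$ and apply it to the orthogonal complement of $U$. We see that for $g$ generic over $U$, the space $L_g$ meets $U$ in a line, with transversality $\gtrapprox1$.

\subsection*{Three theorems}
The first is Corollary 1.10 of Wang and Zahl \cite{WZ}. For each $\e>0$ there is $N$ such that the following holds for small $\rho$. Let $\mathbb T$ be a family of essentially distinct $\rho$-tubes in the unit ball of $\R^3$. Suppose that each convex set $W$ contains at most $m|W|\rho^{-2}$ of them, and that a set $F$ covers at least a proportion $\lambda$ of each tube. Then
\begin{equation}\label{wz}
|F|\gtrsim\rho^{\e}\lambda^Nm^{-1}\rho^2\,\#\mathbb T.
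\end{equation}

Consider lines $\ell(h)=p+hq$, $|h|\lesssim1$, with $p,q\in\R^2$ bounded, and identify them with their graphs in $\R^3$. An \emph{$(a,b)$-plank}, where $0\le b\le a\le1$, is a box with sides $R^{-a},R^{-b},1$, up to factors $R^{o(1)}$.

\begin{lm}\label{kak}
If $h$ is generic over $\ell$, there is an $(a,b)$-plank $W\supset\ell$ with
$$I(\ell;W)+2-a-b\le K(\ell(h)|h).$$
It can be taken independent, over $\ell$, of any given variables.
\end{lm}
\begin{proof}
Put $k=K(\ell(h)|h)$ and let $\e$ be much smaller than $\e_1>0$. Take a definable set $F$ of at most $R^{1+k+\e}$ cubes of side $R^{-1}$ which contains $(\ell(h),h)$. Take also a definable family of at most $R^{K(\ell)+\e}$ lines which contains $\ell$. As $h$ is generic over $\ell$, we may keep only those lines which meet at least $R^{1-\e}$ cubes of $F$.

Let $m=R^{K(\ell)-k-\e_1}$. As long as some box $W$ contains the $R^{-1}$-tubes of at least $mR^2|W|$ remaining lines, remove these lines. By \eqref{wz} and John's theorem, at most $R^{K(\ell)-\e_1/2}$ lines are left. So $\ell$ has been removed, say by an $(a,b)$-plank $W$.

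At most $R^{k-2+a+b+2\e_1}$ boxes of that dyadic size were used. This gives $K(\ell|W)\ge K(\ell)-(k-2+a+b)-2\e_1$. Now apply (K3) and (K2).
\end{proof}

The second is Theorem 1.13 of Ren \cite{R}. Let $1\le k<d$, $k-1<\sigma<s\le k$ and $\e_0>0$. There are $N$ and $M_0$, independent of $\e_0$, and $\kappa>0$ such that the following holds for $r_0\le1$ and $M\ge M_0$. Let $\mu,\nu$ be measures of mass at most one on the unit ball of $\R^d$. Suppose that their supports are at distance $\sim1$ and that they give mass $\lesssim r^s$ to $r$-balls. Call the $r_0$-neighbourhood of a $k$-plane \emph{heavy} if its $(\mu+\nu)$-measure is at least $1/M$. Let $A$ be the set of pairs lying in a common heavy neighbourhood. Then there is a set $B$ with $\mu\times\nu(B)\lesssim M^{-\kappa}$ such that, for each $r$-tube $T$ through a point $x\in\spt\mu$,
\begin{equation}\label{ren}
\nu(\{y\in T:(x,y)\notin A\cup B\})\lesssim r^\sigma r_0^{k-1-\sigma-N\e_0}M^N.
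\end{equation}

\begin{lm}\label{beck}
Let $1\le k<d$, $k-1<s\le k$ and $\e_1>0$. There is $\e>0$ with the following property. Let $q'$ be a copy of $q\in\R^d$ such that $|q|\le R^\e$, $|q-q'|\ge R^{-\e}$, $I(q;q')\le\e$ and $K(q_a)\ge sa-\e$ for $0\le a\le1$. Suppose that the line through $q$ and $q'$ has complexity at most $k-1+\e$ over $q$. Then there is an affine $k$-plane $\Pi$ with $K(\Pi)\le\e_1$ and $\dist(q,\Pi)\le R^{-1/4}$.
\end{lm}
\begin{proof}
We may assume that $\e_1$ is small. At a cost $O(\e)$ we apply a similarity which puts $q$ and $q'$ in known cubes of the unit ball, at distance $\sim1$.

Take a definable set of at most $R^{K(q)+\e}$ cubes of side $R^{-1}$ which contains $q$. Spread mass $R^{-K(q)-C\e}$ on each of them. Then delete all dyadic cubes $Q$ of mass greater than $(\operatorname{diam}Q)^s$. If $C$ is large, the point $q$ survives, because $K(q_a)\ge sa-O(\e)$. This defines $\mu$, and $\nu$ is defined from $q'$ in the same way. Every definable set of pairs of cubes containing $(q,q')$ has $\mu\times\nu$ measure at least $R^{-O(\e)}$.

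Let $r_0=R^{-1/2}$ and $M=R^{\e_1/2}$. Among the planes with heavy neighbourhoods choose a maximal $R^{-1/3}$-separated family. The neighbourhoods of two of its planes meet within $O(R^{-1/6})$ of a $(k-1)$-plane. Their intersection therefore has measure $\lesssim R^{-(s-k+1)/6}$, which is much less than $M^{-2}$. So the family has $O(M)$ members, and it suffices to show that $q$ is within $O(R^{-1/3})$ of one of them.

If it is not, then $(q,q')$ lies in a definable set of pairs of cubes which misses $A$, and whose sections are each covered by $R^{k-1+O(\e)}$ tubes of radius $R^{-1}$ through the base point. Fix $\sigma$ and take $N\e_0=(\sigma-k+1)/2$. By \eqref{ren} this set has measure $\lesssim M^{-\kappa}+R^{-(\sigma-k+1)/4+O(\e)}M^N$. For small $\e$ this is a contradiction.
\end{proof}

The third is the $\ell^p$ decoupling theorem of Bourgain and Demeter \cite{BD}, in the conical form proved in \cite{GO}. Consider a compact piece of a cone in $\R^{n+1}$ with $n-1$ non-zero principal curvatures, of arbitrary signs. Let $\widehat F$ be supported in its $\rho^2$-neighbourhood. Write $F=\sum F_i$ by a smooth decomposition into $M\sim\rho^{1-n}$ sectors of angle $\rho$. Then
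\begin{equation}\label{bd}
\|F\|_p\le C_\e\rho^{-\e}M^{1/2-1/p}\Big(\sum_i\|F_i\|_p^p\Big)^{1/p},\qquad p=\frac{2(n+1)}{n-1}.
\end{equation}

\section{Proof of Theorem \ref{main}}

In this section we assume \eqref{dec}, and we put $D=n(n-1)/2$.

We first deduce the last assertion of Theorem \ref{decay}. The norm in \eqref{dec} is an $O(R)$-Lipschitz function of $g$. Hence the set where it exceeds $R^{-\e/2}$ can be covered by $\lesssim R^{-\e/2}\rho^{-D}$ balls of radius $\rho=R^{-1-\e}$. The $g$ lying in these sets for infinitely many $R=2^k$ form a set of dimension at most $D-\e/4$. For all other $g$ the Littlewood--Paley series of $\mu*_g\nu$ converges in $L^1$.

\begin{proof}[Proof of Theorem \ref{main}]
We use the codimension method of Hawkes \cite{Ha}. By Frostman's lemma, see \cite{M3}, we may assume that $A$ and $B$ are compact subsets of the unit ball carrying non-zero measures $\mu$ and $\nu$ as in Theorem \ref{decay}. Fix $0<u<s+t-n$ and $s'$ with $n-t<s'<s-u$.

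Perform fractal percolation, retaining each dyadic subcube with probability $2^{-u}$. Let $\Gamma_k$ be the $k$-th generation and let $\Gamma$ be the compact limit set. The measures $2^{ku}\mu|_{\Gamma_k}$ form a martingale, and their expected $s'$-energies are $\lesssim I_{s'+u}(\mu)<\infty$. So they converge almost surely to a measure $\mu^\Gamma$ on $A\cap\Gamma$ of finite $s'$-energy, and $\mathbb E\mu^\Gamma=\mu$. A measure of finite $s'$-energy is a countable sum of multiples of $s'$-Frostman measures.

Let $\e$ come from Theorem \ref{decay} for $s'$ and $t$. Let $\theta$ be any probability measure on $O(n)$ which vanishes on sets of dimension at most $D-\e/4$. By Fubini's theorem, for $\theta$ almost all $g$ the measure $\mu^\Gamma*_g\nu$ is almost surely absolutely continuous. Fix such a $g$ and put
$$N_g=\{z:\mathcal H^u_\infty(A\cap(g(B)+z))=0\}.$$
This set is Borel jointly in $(g,z)$, by the upper semicontinuity of Hausdorff content on compact sets.

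A fixed set of zero $\mathcal H^u$ measure almost surely misses $\Gamma$. So almost surely $\mathcal L^n$ almost no point of $N_g$ lies in $(A\cap\Gamma)-g(B)$, and then $\mu^\Gamma*_g\nu(N_g)=0$. Taking expectations, we find that $\mu*_g\nu$ is absolutely continuous and $\mu*_g\nu(N_g)=0$.

Choosing $\theta=\theta_n$ and letting $u\uparrow s+t-n$ along a sequence gives \eqref{int}. If the Borel set $\{g:\mathcal L^n(\Rn\setminus N_g)=0\}$ had dimension greater than $D-\e/4$, a Frostman measure $\theta$ on it would give a contradiction.
\end{proof}

\section{The dimension estimate}\label{sdim}

We begin with a lemma of Nikodym type.

\begin{lm}\label{nik}
Let $g$ be generic over $Y$ and let $w\in S^{n-1}$ be arbitrary. There is $k\in SO(w^\perp)$, generic in this group over any given variables, such that $gk$ is generic over $Y$.
\end{lm}
\begin{proof}
We may assume that $n\ge3$. Choose a $3$-dimensional subspace $E$ generic over all given variables. Write $g=g^0q$, where $q\in SO(E)$ and $g^0$ is determined by the coset $gSO(E)$. Then $q$ is generic over $(Y,E,g^0)$, and we work over these variables.

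Let $k$ be a rotation of the plane $E\cap w^\perp$ by a small generic angle. The coset $qSO(E\cap w^\perp)$ is a line $\ell$ in $SO(3)=\R P^3$, and $qk$ is a generic point of it. Apply Lemma \ref{kak} in an affine chart, with $W$ independent of $q$ over $\ell$. Since $q\in W$,
$$3=K(q)\le I(\ell;W)+3-a-b\le K(qk).$$
Thus $gk$ is generic over $Y$.

Repeat this step a fixed large number of times. The product of the rotations is an algebraic function of the planes and angles. Its differential maps onto the tangent space of $SO(w^\perp)$ outside a proper subvariety. By \L ojasiewicz's inequality, such a function takes generic points to generic points.
\end{proof}

\begin{thm}\label{flat}
Let $e=(x,y)$ be bounded, let $g$ be generic over $e$ and put $z=\pi_ge$. Then
$$K(z|g)\ge\min_{0\le a\le1}\{K(e_a)+n(1-a)\}-\tfrac12I(x;y).$$
\end{thm}

For $n=2$ and $I(x;y)=0$ this is a discretized form of the dimension theorem of \cite{PST}. The lines in $\R^3$ used below are the ones in that paper.

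\begin{proof}
Put $\phi(a)=K(e_a)-na$. For $0\le b\le a\le1$ define
$$\Phi(b,a)=\sup_gK(e_a|e_b,g,(\pi_ge)_a),\qquad\Delta(b,a)=\Phi(b,a)-\phi(a)+\min_{[b,a]}\phi.$$
The supremum is over $g$ generic over $e$, and it is attained by (K3). We must show that $\Delta(0,1)\le I(x;y)/2$. Suppose not.

The function $\Delta$ is continuous and vanishes on the diagonal. Take a shortest interval $[b,a]$ with $\Delta(b,a)\ge\Delta(0,1)$. Work over $e_b$, magnify by $R^b$, and replace $R$ by $R^{a-b}$. Only $g_{a-b}$ affects $\Phi(b,a)$, and $I(x_a;y_a|e_b)\le I(x;y)$. So we may assume that
\begin{equation}\label{minimal}
\kappa:=\Delta(0,1)>\tfrac12I(x;y),\qquad\Delta(b,a)<\kappa\ \text{ if }[b,a]\neq[0,1].
\end{equation}
Write $\Phi=\Phi(0,1)$ and choose $g$ with $K(e|g,z)=\Phi$.

\emph{Reduction to $\R^3$.} Choose a $2$-dimensional subspace $P$ generic over $(e,g)$, and let $H=\{(gp,p):p\perp P\}$. Write $g=g^0k^h$. Here $g^0$ is determined by $H$, and $k^h$ rotates $P$ by the angle $2\arctan h$, with $h$ bounded. The pair $(H,h)$ is generic over $e$. Let $z_\parallel$ and $z_\perp$ be the components of $z$ along $gP$ and $(gP)^\perp$. The second does not depend on $h$. Put $Y=(H,z_\perp)$.

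Identify $P$ with $\mathbb C$, and let $\xi$ and $\zeta$ be the $P$-components of $(g^0)^{-1}x$ and $y$. Then
$$(1-ih)(g^0)^{-1}z_\parallel=(\xi-\zeta)-ih(\xi+\zeta)=:\ell_e(h).$$
Lemma \ref{kak} over $Y$ gives an $(a,b)$-plank $W\supset\ell_e$ with
\begin{equation}\label{plank}
K(e|Y,W)\ge\Phi+2-a-b.
\end{equation}

Let $e',e''$ have the same $z_\perp$ as $e$, and let their lines lie in $W$. Then $\dist(e'-e,H)\lessapprox R^{-b}$. Moreover, the increments of $\xi-\zeta$ and of $i(\xi+\zeta)$ lie within $R^{-a+o(1)}$ of one real line in $\mathbb C$. It follows that
\begin{equation}\label{null}
|\langle e'-e,e''-e\rangle|\lessapprox R^{-a}.
\end{equation}

\emph{The plank is a thin slab.} Choose $h'$ generic over everything so far, and put $g'=g^0k^{h'}$ and $z'=\pi_{g'}e$. Given $(Y,W,h')$, the point $z'_\parallel$ lies in a known $R^{-a}\times R^{-b}$ rectangle. Also $K(e|g',z')\le\Phi$. Comparison with \eqref{plank} gives
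\begin{equation}\label{equal}
K(e|g',z',H,W)=K(e|g',z')=\Phi,\qquad K(z'_\parallel|Y,W,h')=2-a-b.
\end{equation}

Let $e'$ be an independent copy of $e$ over $(g',z',H,W)$. By \eqref{equal}, $I(e';H|e,g')=0$. So $P$ is generic over $(e,e',g')$. As $e'-e$ lies in $L_{g'}$ up to $O(R^{-1})$, this implies
$$|e'-e|\lessapprox\dist(e'-e,H)+R^{-1}\lessapprox R^{-b}.$$
If $|e'-e|\le R^{-b'}$ for some $b'>0$, then (K2) and \eqref{equal} give $\Phi(b',1)\ge\Phi$. Then $\Delta(b',1)\ge\kappa$, contrary to \eqref{minimal}. Hence $b=0$ and $\dist(e'-e,H)\gtrapprox1$.

Suppose that $a<1$. By \eqref{equal}, $K(z'|z'_a,z_\perp,g',P)=2(1-a)$. An independent copy $z^*$ of $z'$ over $(z'_a,z_\perp,g',P)$ therefore has $|z^*-z'|\gtrapprox R^{-a}$. The difference $z^*-z'$ lies in $g'P$ up to $O(R^{-1})$, so $I(z^*;P|g',z')\ge(n-2)(1-a)$. Thus
$$K(z'|g',z'_a)\ge K(z^*|g',z')\ge n(1-a).$$
By (K1) this gives $\Phi(0,a)\ge\Phi-\phi(1)+\phi(a)$. So $\Delta(0,a)\ge\kappa$, again contrary to \eqref{minimal}. Hence $a=1$.

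\emph{Two independent directions.} Repeat the construction of $h',g',e'$ with a new generic $h''$, obtaining $g''$ and $e''$. The lines $\ell_e$ and $\ell_{e''}$ cross at height $h''$, at an angle $\gtrapprox1$. So $(e,e'',H)$ determines $h''$, and
$$K(e''|e,e',g',H)\ge\Phi+1.$$
The vector $\pi_{g'}(e''-e)$ has length $\gtrapprox1$ and lies in $g'P$. Since $P$ is generic over $(e,e',g')$, we get $I(e'';H|e,e',g')\ge n-2$. Therefore
\begin{equation}\label{lower}
K(e''|e,e',g')\ge\Phi+n-1.
\end{equation}

On the other hand, $g''$ is generic over $e''$. Apply Lemma \ref{nik} with $w$ the direction of $y''-y$. We get $g^*$, generic over $e''$, with $\pi_{g^*}(e''-e)=O(R^{-1})$ and $K(g^*|e,e'')\ge\dim O(n)-(n-1)$. As $e''$ is a copy of $e$, it has the same $\Phi$. Hence
$$K(e''|e)\le K(e''|g^*,\pi_{g^*}e'')+n-1\le\Phi+n-1.$$
Together with \eqref{lower}, this shows that $I(e'';e',g'|e)=0$.

Take successive independent copies $(e^i,g^i)$, $i=1,\dots,n$, of $(e',g')$ over $(e,e'')$. Over $e$, each is independent of the earlier ones and of $(e'',g'')$. By Lemma \ref{angle}, the vectors $e^i-e$ span a parallelepiped of volume $\gtrapprox1$. Let $\Sigma$ be their orthogonal complement for $\langle\cdot,\cdot\rangle$. It has dimension $n$, and by \eqref{null} it contains $e''-e$ up to $R^{-1+o(1)}$.

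The rotation $g''$ is generic over $\Sigma$. So Lemma \ref{angle} shows that $|\langle v,v\rangle|\le|v|^2/2$ on $\Sigma$. Hence each of $x''$ and $y''$ determines $e''$ over $(e,\Sigma)$. We obtain
$$\Phi+n-1\le K(e''|e,\Sigma)\le\min\{K(x),K(y)\}\le\tfrac12\big(n+\phi(1)+I(x;y)\big).$$
But $\Phi\ge\kappa+\max\{\phi(1),0\}$ and $n\ge2$. So $\kappa\le I(x;y)/2$, a contradiction.
\end{proof}

The next consequence says that, above the critical dimension, information which is constant on the fibres is trivial.

\begin{lm}\label{inv}
Let $\beta>0$ and $\e\ge0$. Suppose that $K(e_b)=0$ and that $K(e_a)\ge(n+\beta)(a-b)-\e$ for $b\le a\le1$. Let $J$ be a variable with $I(x;y|J)\le\e$, and let $g$ be generic over $(e,J)$. Then
$$K(J)\le\frac{n+\beta}{\beta}\big(K(J|g,z)+2\e\big).$$
\end{lm}
\begin{proof}
By (K1), $K(z|g,J)\le n(1-b)-K(J)+K(J|g,z)$. For $a\ge b$, the number $K(e_a|J)$ is non-negative and at least $(n+\beta)(a-b)-\e-K(J)$. So it is at least $n/(n+\beta)$ times the latter quantity. Theorem \ref{flat} over $J$ now gives
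$$K(z|g,J)\ge n(1-b)-\tfrac n{n+\beta}K(J)-2\e.$$
Compare the two bounds.
\end{proof}

\section{High frequencies and collinear fibres}\label{slines}

From now on we suppose that \eqref{dec} fails for all $\e$ and $C$. Then there are $R_j\to\infty$ and measures $\mu_j,\nu_j$ for which its left side is $\gtrapprox1$. For a function $G$ on $O(n)\times\Rn$ put
$$\Xi_G(e)=\int G(g,\pi_ge)\,d\theta_ng.$$
By duality there is $G$ such that $|G|\lesssim1$, each $G(g,\cdot)$ has spectrum in $\{|\xi|\sim R\}$, and $|\Xi_G|\gtrapprox1$ on a set of $\mu\times\nu$ measure $\gtrapprox1$. We take $\mu,\nu,G$ as the data and choose $e=(x,y)$ in this set by (K4). Then $I(x;y)=0$ and $K(e_a)\ge(s+t)a$.

Let $\beta=(s+t-n)/2$ and $f(a)=K(e_a)-(n+\beta)a$. The Lipschitz function $a\mapsto\min_{[a,1]}f$ increases from $0$ to at least $\beta$. So there is $b\in(0,1)$ at which it has a positive derivative and $f$ is differentiable. Then $f\ge f(b)$ on $[b,1]$. Work over $e_b$, magnify by $R^b$, and replace $R$ by $R^{1-b}$. After this, for some $\alpha\ge\beta$,
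\begin{equation}\label{prof}
I(x;y)=0,\quad K(e_a)\ge(n+\beta)a,\quad K(e_a)=(n+\alpha)a+o(a)\ \text{ as }a\to0.
\end{equation}

Call $G$ \emph{admissible} if it is definable, $|G|\lesssim1$, its spectra lie in $\{|\xi|\sim R\}$, and $|\Xi_G(e)|\gtrapprox1$. The rescaled function is admissible.

Let $g$ be generic over $e$ and put $z=\pi_ge$. Theorem \ref{flat} over $e_a$ gives $K(z|g,e_a)\ge n+\beta a-K(e_a)$. Hence
\begin{equation}\label{long}
K(e_a|g,z)\ge\beta a\quad\text{for }0\le a\le1.
\end{equation}

A \emph{plate of precision} $c$ is an affine plane $e^0+U$ of complexity zero such that
$$U=V\times V',\qquad\dim U=n+1,\qquad\dist(e,e^0+U)\lessapprox R^{-c}.$$
We take $e^0$ bounded. Plates of precision $0$ exist trivially. Given a plate, let $S$ be the linear map which is the identity on $U$ and multiplication by $R^{-c}$ on the Euclidean complement $U^\perp$. Put
$$\tilde e=(\tilde x,\tilde y)=S^{-1}(e-e^0),\qquad d_g(\xi)=\dist((\xi,g^{-1}\xi),U).$$
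Then $|\tilde e|\lessapprox1$. Finally, fix $\tau=\beta/(10n)$.

\begin{lm}\label{line}
Consider a plate of precision $c\le1/2-2\tau$. Let $G$ be admissible, with $d_g\lessapprox R^{1-c}$ on the spectrum of $G(g,\cdot)$ for all $g$. Then there are $g$, generic over $e$, and a line $\ell\subset e+L_g$ such that
\begin{equation}\label{ell}
\dist(e,\ell)\le R^{-c-\tau/3},\qquad I(e;\ell|g,z)=0.
\end{equation}
If also $d_g\gtrapprox R^{1-c}$ on the spectra, then $\ell$ makes an angle $\gtrapprox R^{-c}$ with $U$.
\end{lm}
\begin{proof}
Let $r=R^{-1+c+\tau}$, so that $r\le R^{-c-2\tau}$ and $r^2R\le R^{-2\tau}$. Let $\omega$ be a smooth probability density adapted to the ball $\{|M|\le r\}$ in the space of skew-symmetric matrices. Denote the dimension of this space by $D$.

By the invariance of $\theta_n$, $\Xi_G(e)$ is the average over $g$ of
$$\int G\big(\exp(M)g,\ x-\exp(M)gy\big)\,\omega(M)\,dM.$$
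This is an $O(1/r)$-Lipschitz function of $g$. So we can choose $g$ in our net, generic over $e$, at which its modulus is $\gtrapprox1$. Put $p=gy$ and
$$\Theta(z',p')=\int G(\exp(M)g,\ z'-Mp')\,\omega(M)\,dM.$$
Linearizing the exponential costs $O(r^2R)$. Hence $|\Theta(z,p)|\gtrapprox1$.

Let $\xi_0$ be a unit vector with $d_g(\xi_0)=0$. By transversality, the spectra of the functions $G(\exp(M)g,\cdot)$ lie within $R^{1-c+o(1)}$ of $\R\xi_0$. Also $M\xi_0\perp\xi_0$. By Bernstein's inequality, $|\nabla_{p'}\Theta|\lesssim R^{c+\tau}$, and the derivative in $p'$ along $\xi_0$ is $\lessapprox R^\tau$.

Let $J=\tilde e_{2\tau}$, and let $B$ be the cell of size $r$ containing $z$. By transversality, $(g,J,B)$ determines a point $p^*$ such that $p-p^*$ is $\lessapprox R^{-2\tau}$ along $\xi_0$ and $\lessapprox R^{-c-2\tau}$ across it. Therefore $|\Theta(z,p^*)|\gtrapprox1$.

We have $I(x;y|J)=0$ and $K(J)\le\beta/2$. So the minimum in Theorem \ref{flat}, applied over $J$, is attained at some $a\le1/2$. For this $a$ we trivially have $K(z_{1/2}|g,J)\le K(e_a|J)+n(1/2-a)$. It follows that $K(z|z_{1/2},g,J)=n/2$. Hence $z$ is generic in $B$ over $(g,J,B)$. Since $\Theta$ is $O(R)$-Lipschitz in its first variable, we conclude that
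\begin{equation}\label{ltwo}
\int_B|\Theta(z',p^*)|^2\,dz'\gtrapprox r^n.
\end{equation}

Let $\chi$ be a bump function equal to one on a large dilate of $B$. Put $F(M,z')=G(\exp(M)g,z')\omega(M)\chi(z')$. The measure
$$m=r^{D-n}|\widehat F(\Omega,\xi)|^2\,d\Omega\,d\xi$$
has mass $\lesssim1$ and is definable from $(g,B)$.

On $B$ we have $\Theta(z',p^*)=\int F(M,z'-Mp^*)\,dM$. The Fourier transform of the right side is $\widehat F(\xi\wedge p^*,\xi)$, where $\xi\wedge p^*$ denotes the functional $M\mapsto\xi\cdot Mp^*$. Since $F$ is supported in $\{|M|\le r\}$, the function $|\widehat F|^2$ is dominated by its rapidly decaying averages in $\Omega$ at scale $1/r$. By \eqref{ltwo} and Plancherel's theorem, $m$ therefore gives mass $\gtrapprox1$ to the set
$$\{(\Omega,\xi):|\Omega-\xi\wedge p^*|\le R^{\tau/2}/r\}.$$
Discarding negligible mass, we may also require $\xi$ to be within $R^{\tau/2}/r=R^{1-c-\tau/2}$ of the spectrum of some $G(\exp(M)g,\cdot)$.

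By (K4), choose $(\Omega,\xi)$ in this set with $I(e;\Omega,\xi|g,z)=0$. Then also $|\Omega-\xi\wedge p|\lesssim R^{\tau/2}/r$. This places $p$ within $O(R^{-c-\tau/2})$ of a line parallel to $\xi$ and determined by $(\Omega,\xi)$. The image of that line under $p'\mapsto(z+p',g^{-1}p')$ is the required $\ell$. Its direction is $(\xi,g^{-1}\xi)$, which gives the last assertion.
\end{proof}

\begin{lm}\label{local}
For every plate of precision $c\le1/2-2\tau$ there is an admissible $G$ with $d_g\lessapprox R^{1-c}$ on its spectra.
\end{lm}
\begin{proof}
Decompose an admissible function smoothly in frequency into $O(\log R)$ pieces. On one piece $d_g\lesssim R^{1-c}$, and on each of the others $d_g$ has a fixed dyadic size. The multipliers are bump functions composed with linear maps, so they are uniformly bounded on $L^\infty$. One of the pieces is admissible.

Suppose that $d_g=R^{1-c'+o(1)}$ on that piece, with $c'<c$. Apply Lemma \ref{line} with precision $c'$, and let $e'$ be an independent copy of $e$ over $(g,z,\ell)$. By \eqref{long} and (K2), $|e-e'|\gtrapprox1$. Both points are within $R^{-c'-\tau/3}$ of $\ell$ and within $R^{-c+o(1)}$ of the plate. This contradicts the last assertion of Lemma \ref{line}.
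\end{proof}

\begin{lm}\label{top}
No plate has precision greater than $1/2-5\tau$.
\end{lm}
\begin{proof}
It suffices to consider a plate of precision $c\le1/2-2\tau$. Take $G$ from Lemma \ref{local}, and restrict $\Xi_G$ to a translate of $U$. The spectrum of the restriction lies within $R^{1-2c+o(1)}$ of the cone
$$\{(\xi,\xi')\in V\times V':|\xi|=|\xi'|\sim R\}.$$
This cone has $n-1$ non-zero principal curvatures.

Split the restriction into $M=R^{c(n-1)+o(1)}$ sectors. By \eqref{trans}, the $g$ contributing to a given sector have measure $\lessapprox1/M$. So each piece is $\lessapprox1/M$ in $L^\infty$. Multiply by a Schwartz function with compact spectrum and apply \eqref{bd}. On bounded parts of the translate this gives
$$\int|\Xi_G|^p\lessapprox M^{-p/2}=R^{-c(n+1)+o(1)}.$$

Integrating over the translates, we find that the integral of $|\Xi_G|^p$ over a bounded part of the $R^{-c+o(1)}$-neighbourhood of the plate is $\lessapprox R^{-2nc}$. The function $\Xi_G$ is $O(R)$-Lipschitz and $|\Xi_G(e)|\gtrapprox1$. Hence $n+\beta\le K(e)\le2n(1-c)$, that is, $c\le1/2-5\tau$.
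\end{proof}

\section{Proof of Theorem \ref{decay}}\label{srigid}

Let $c^*\le1/2-5\tau$ be the supremum of the precisions of plates. Let $\eta\to0$ along a sequence. For each $\eta$ choose a plate of precision $c\ge c^*-\eta^2$. Then choose $g$ and $\ell$ satisfying \eqref{ell}, by Lemmas \ref{local} and \ref{line}. We shall construct plates of precision $c+\gamma\eta$, with $\gamma>0$ independent of $\eta$. This contradiction will prove \eqref{dec}.

Put $\delta=R^{-\eta}$. \emph{In this section $p_a$ denotes the rounding of $p$ to precision $\delta^a$.} Let $K'$ and $I'$ be the limits of $K/\eta$ and $I/\eta$ along a free ultrafilter in $\eta$. The words ``determined'' and ``generic'' now allow an error $o(\eta)$. We add ``exactly'' for their earlier meaning. Copies are taken for each $\eta$ separately.

Call a real quantity \emph{moderate} if it is at most $\delta^{-o(1)}$ in modulus, and \emph{negligible} if it is at most $\delta^\gamma$ for some fixed $\gamma>0$. The moderate quantities modulo the negligible ones form an ordered field $\F$. We do linear algebra over $\F$. Images and intersections of subspaces over $\F$ are represented by real subspaces, obtained by discarding negligible singular values. By (K2), if an independent copy of $p$ over $Y$ equals $p$ over $\F$, then $p_\gamma$ is exactly determined by $Y$ for some $\gamma>0$.

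\subsection*{Step 1: the rescaled configuration}
Put $Z=\pi_gS$ and $\tilde\ell=S^{-1}(\ell-e^0)$. The distance from $\tilde e$ to $\tilde\ell$ is less than any power of $\delta$. Let $v$ be a unit vector along $\tilde\ell$, and write $Sv=(gw,w)$. By \eqref{long}, independent copies of $e$ over $(g,z,\ell)$ are $\gtrapprox1$ apart. Hence $|w|\gtrapprox1$.

By \eqref{prof}, for each fixed $b$ the growth hypothesis of Lemma \ref{inv} holds over $e_b$, with $\beta/2$ in place of $\beta$ and with $\e=o(\eta)$. Theorem \ref{flat} then shows that
\begin{equation}\label{zgen}
z\text{ is generic in its $\delta^b$-ball over }(g,e_b).
\end{equation}

Since $|w|\gtrapprox1$, the pair $(e_a,\ell)$ determines $\tilde e_a$. By \eqref{ell}, so does $(e_a,g,z)$. Lemma \ref{inv} over $e_a$ shows that $e_a$ alone determines $\tilde e_a$. From this, \eqref{prof}, \eqref{ell} and \eqref{zgen} we get
\begin{equation}\label{reg}
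K'(\tilde e_a)=(n+\alpha)a,\qquad K'(\tilde e_a|g_a,z_a)=K'(\tilde e_a|g,z,\ell)=\alpha a.
\end{equation}

Two independent copies of $\tilde e_a$ over $(g,z,\ell)$ determine $\tilde\ell_a$. By \eqref{reg}, they are jointly independent of $(g,z,\ell)$ over $(g_a,z_a)$. Therefore
\begin{equation}\label{lip}
K'(\tilde\ell_a|g_a,z_a)=0.
\end{equation}
In the same way, \eqref{reg} and \eqref{lip} hold over $\tilde e_b$ for the magnified point $\delta^{-b}(\tilde e-\tilde e_b)$, the magnified line, and the image of this point under $Z$.

\subsection*{Step 2: a tangent space}
Let $(g^i,\ell^i)$, $i=1,\dots,n-1$, be successive independent copies of $(g,\ell)$ over $(e,g_1,v_1)$, with directions $v^i$. By \eqref{lip}, each $g^i$ is generic in the $\delta$-ball about $g$, over $e,g,\ell$ and the earlier copies. Define
$$\V=\operatorname{span}\{v,\ \delta^{-1}(v^1-v),\dots,\delta^{-1}(v^{n-1}-v)\}.$$
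Since $Zv=0$ and $\pi_{g^i}Sv^i=0$,
\begin{equation}\label{slope}
Z\big(\delta^{-1}(v^i-v)\big)=\delta^{-1}(g^i-g)w+O(\delta).
\end{equation}
Up to $O(\delta)$ these are independent generic vectors in $(gw)^\perp$. So over $\F$ we have $\dim\V=n$, and $Z$ maps $\V/v$ isomorphically onto $(gw)^\perp$. In particular,
\begin{equation}\label{orth}
S\text{ is injective on }\V,\qquad\langle Su,Sv\rangle=0\ \text{ for }u\in\V.
\end{equation}
By \eqref{lip}, $\V_1$ is determined by $(e_2,g,g^1,\dots,g^{n-1})$.

We now magnify the $\delta$-tube about $\tilde\ell$. Choose an axis $p+\R v^*$ for it, definable from $(g,\tilde\ell_1)$, with $|v^*|=1$ and $Zv^*=0$. Write
$$\tilde e=p+hv^*+\delta u,\qquad u\perp v^*,\qquad q=(h,u).$$
In these coordinates $\tilde\ell$ and $\tilde\ell^i$ become lines $\lambda$ and $\lambda^i$ through $q$, with moderate slopes $\omega$ and $\omega^i$. Over $\F$ we have $\omega^i-\omega\equiv\delta^{-1}(v^i-v)$ modulo $v$. Put
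$$T=\big(g,\ \tilde\ell_1,\ (gw\cdot Zu)_1\big).$$
This variable is determined by $(g,z)$. We claim that for $0\le a\le1$,
\begin{equation}\label{tube}
K'(q_a|T)=(n-1+\alpha)a,\quad K'(q_a|T,\lambda_1)\ge\alpha a,\quad K'(q_a|T,\lambda^i_1)\ge\alpha a.
\end{equation}

By \eqref{zgen}, $(Zu)_a$ has complexity $(n-1)a$ over $T$. Together with $T$ it determines $z_{1+a}$, and hence $\lambda_a$ by \eqref{lip}. By \eqref{reg}, the position on this line has complexity $\alpha a$, even when $(g,z,\ell)$ is known. This proves the first two claims.

For the third, \eqref{slope} shows that $gw\cdot Zu$ is constant along $\lambda^i$ up to $\delta^{1-o(1)}$. So $T$ and $\lambda^i_1$ are determined by $(g,g^i,\pi_{g^i}e,\ell^i)$. By construction, $I'(g;e,\ell^i|g^i)=0$. Now apply \eqref{reg} to $(g^i,\ell^i)$.

Let $q'$ be an independent copy of $q$ over $(T,\lambda^1_1)$. By \eqref{tube}, $|q-q'|$ is not negligible, so the two points determine $\lambda^1_1$. By \eqref{slope}, $K'(\lambda^1_1|q_1,T)\ge n-1$. Thus
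$$n-1+\alpha\ge K'(q'_1|q_1,T)\ge K'(\lambda^1_1|q_1,T)+\alpha\ge n-1+\alpha.$$
So $q_1$ and $q_1'$ are independent over $T$, and their line has complexity $n-1$ over $(q_1,T)$.

Apply Lemma \ref{beck} over $T$, with $k=n$, $s=\min\{n,n-1+\alpha\}$ and $1/\delta$ in place of $R$. We get an affine $n$-plane $\Pi$, determined by $T$, which contains $q$ over $\F$. By \eqref{tube}, an independent copy of $q$ over $(T,\Pi,\lambda^i_1)$ is a second point of $\Pi\cap\lambda^i$. Hence $\lambda^i\subset\Pi$ over $\F$, and likewise $\lambda\subset\Pi$. So the slices $\{h=\text{const}\}$ of $\Pi$ are parallel to the span of the $\omega^i-\omega$. This span and $v$ generate $\V$. We conclude that
\begin{equation}\label{fibre}
\V_\gamma\text{ is determined by }(g,z)\text{ for some }\gamma>0.
\end{equation}

Repeat the argument over $\tilde e_2$ for the point $\delta^{-2}(\tilde e-\tilde e_2)$. The directions $v,v^i$, and hence $\V$, are unchanged. Put
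$$d=(d^x,d^y)=\delta^{-3}(\tilde e-\tilde e_3),\qquad Y=(\tilde e_3,g,g^1,\dots,g^{n-1},v_1,\V_1).$$
Then $I'(e;Y|e_3)=0$. Given $Y$ and the new $T$, the new coordinate $h$ is known up to $O(\delta)$. So $d$ lies in a known coset of $\V$, over $\F$. Given $Y$, the new $T$ amounts to the single number $(gw\cdot Zd)_1$. By \eqref{zgen}, the other $n-1$ coordinates of $Zd$ remain generic.

From now on, $d$ and its linear images are rounded to precision $\delta^a$ inside $K'$. Here $a>0$ is fixed, and so small that the finitely many negligible errors which occur are below $\delta^a$. The last paragraph and \eqref{reg} give
\begin{equation}\label{slice}
\begin{gathered}
K'(d|Y)=(n+\alpha)a,\qquad K'(d|Y,\,d\bmod v)=\alpha a,\\
K'(d|Y,\,d\bmod\V)\ge(n-1+\alpha)a.
\end{gathered}
\end{equation}
Thus $d\bmod v$ is generic in its coset of $\V/v$. Consequently, every linear map $f$ determined by $Y$ with $f(v)=0$ satisfies
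\begin{equation}\label{sat}
K'(f(d)|Y)\ge a\dim f(\V).
\end{equation}

\subsection*{Step 3: the product hull}
Let $\X$ and $\X'$ be the projections of $\V$ to the two factors $\Rn$, over $\F$. Put $\U=\X\times\X'$, and adjoin these spaces to $Y$. Both components $v^x,v^y$ of $v$ are non-zero over $\F$.

By \eqref{sat}, $d^x\bmod v^x$ has complexity at least $(\dim\X-1)a$ over $Y$. By \eqref{slice}, $d^x$ has complexity at least $\alpha a$ even when $d\bmod v$ is known. The same holds for $d^y$. Hence
\begin{equation}\label{hull}
K'(d^x|Y)\ge(\dim\X-1+\alpha)a,\qquad K'(d^y|Y)\ge(\dim\X'-1+\alpha)a.
\end{equation}
As $I'(x;y|Y)=0$, the left sides add up to $(n+\alpha)a$. So $\dim\U\le n+2-\alpha$, and therefore $\dim\U\le n+1$.

\subsection*{Step 4: the hull does not depend on the rotation}
Let $(\hat g,\hat\ell,\hat Y)$ be an independent copy of $(g,\ell,Y)$ over $e$, and mark the associated objects with a hat. We show that $\hat\U=\U$ over $\F$.

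We have $I'(e;Y,\hat Y|e_3)=0$. So \eqref{slice} holds over $(Y,\hat Y)$, for both $\V$ and $\hat\V$. Each of $d\bmod\V$ and $d\bmod\hat\V$ thus has complexity at most $a$. Given both, $d$ still has complexity at least $(n-2+\alpha)a$. Hence $\dim(\V\cap\hat\V)\ge n-1$.

Suppose that $\hat\X\ne\X$. These spaces have the same dimension, which must then be less than $n$. So $\V$ contains a non-zero vector $u^0=(0,y^0)$, which we choose definably from $\V$. Take a linear functional of the first component which vanishes on $\hat\X$ but not on $\X$. It cuts out of $\V$ a hyperplane which contains $\V\cap\hat\V$, and so equals it. Thus $u^0\in\hat\V$.

Put $f(u)=\langle Su^0,Su\rangle$. This depends only on the second component of $u$. By \eqref{orth}, $f(v)=f(\hat v)=0$ and $f(u^0)\ne0$. So $K'(f(d)|Y)\ge a$ by \eqref{sat}.

Let $\bar d$ be an independent copy of $d$ over $(Y,\hat g,\hat z,\hat\ell)$. Then $\bar d-d$ is a non-negligible multiple of $\hat v$. The rotation $\hat g$ is generic over $(e,Y)$. So \eqref{trans} and \eqref{reg} give
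\begin{equation}\label{many}
K'(\bar d|d,Y)\ge(n-1)a+\alpha a.
\end{equation}

On the other hand $f(\bar d)=f(d)$, so
$$K'(\bar d^y|d,Y)\le K'(d^y|Y)-a.$$
The two components of $S(\bar d-d)$ have the same length. Given $d$, this length is a function of $\bar d^y$, and also a function of $\bar d^x$. It has complexity at least $\alpha a$ over $(d,Y)$, since it locates $\bar d$ on its line. Hence
$$K'(\bar d^x|\bar d^y,d,Y)\le K'(d^x|Y)-\alpha a.$$
Adding the two bounds gives $K'(\bar d|d,Y)\le(n-1)a$, contrary to \eqref{many}. So $\hat\X=\X$, and by symmetry $\hat\X'=\X'$.

\subsection*{Step 5: $\X$ depends only on $x$}
By Step 4, $\hat v\in\U$. So, by \eqref{lip}, $d\bmod\U$ is determined by $(Y,\hat g,\hat z)$. Over $Y$ it consists of a function of $x$ and a function of $y$. Also $\hat g$ is exactly generic over $(e,Y)$. Lemma \ref{inv} over $Y$ therefore gives $K'(d\bmod\U|Y)=0$. In particular, $d^x$ lies in a coset of $\X$ determined by $Y$.

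Let $(Y^*,\X^*)$ be an independent copy of $(Y,\X)$ over $x$. Since $I'(x;Y|x_3)=0$, also $I'(x;Y,Y^*|x_3)=0$. Over $(Y,Y^*)$, the point $d^x$ lies in a known coset of $\X\cap\X^*$, and it still satisfies \eqref{hull}. This forces $\X^*=\X$ over $\F$. So for some $\gamma>0$, $\X_\gamma$ is exactly determined by $x$. Likewise $\X'_\gamma$ is exactly determined by $y$.

\subsection*{Step 6: the new plate}
Let $J$ be the pair of affine planes $\tilde x+\X$ and $\tilde y+\X'$, rounded to precision $\delta^\gamma$ with $\gamma$ small. By Step 5, $I(x;y|J)=0$, and $g$ is exactly generic over $(e,J)$. Since $v\in\U$, \eqref{lip} and \eqref{fibre} give $K'(J|g,z)=0$. By Lemma \ref{inv}, $K'(J)=0$. It remains to remove the error $o(\eta)$.

Let $(J^*,\U^*)$ be an independent copy of $(J,\U)$ over $(g,z,\ell)$. As $K'(J,J^*)=0$, the rotation $g$ is generic over $(J,J^*)$. Over $\F$, the product subspace $S(\U\cap\U^*)$ contains the non-zero vector $Sv\in L_g$. By Lemma \ref{angle}, its dimension is at least $n+1$. In view of Step 3, it follows that $\U=\U^*$, that $\dim\U=n+1$, and that $S$ is injective on $\U$ over $\F$.

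Both affine planes contain $\tilde\ell$, so $J=J^*$ over $\F$. After decreasing $\gamma$, we therefore have $K(J|g,z,\ell)=0$ exactly. By \eqref{ell}, $K(J|g,z)=0$. Lemma \ref{inv} with $\e=0$ now gives $K(J)=0$.

Regard $J$ as an affine plane in $\R^{2n}$. Then $e^0+SJ$ is a product plane of dimension $n+1$ and of complexity zero, and $\dist(\tilde e,J)\lessapprox\delta^\gamma$. There are two cases.

If $c=o(\eta)$, then $\dist(e,e^0+SJ)\le R^{-c}\delta^{\gamma/2}$ at once. Otherwise $S$ is, over $\F$, the orthogonal projection onto $U$. It is injective on $\U$, so $\U+U^\perp=\F^{2n}$. Hence $\tilde e$ differs from a point of $J$ by a vector of $U^\perp$ of length at most $\delta^{\gamma/2}$. Applying $S$ gives the same bound as in the first case.

We have found a plate of precision at least $c^*-\eta^2+\gamma\eta/2$. For small $\eta$ this exceeds $c^*$. This contradiction proves \eqref{dec}, and with it Theorems \ref{decay} and \ref{main}.\qed

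\section{Examples}

Neither the threshold nor the dimension in Theorem \ref{main} can be improved.

\begin{ex}
Let $A$ and $B$ be compact Ahlfors regular sets of dimensions $s$ and $t$, so that $\dim A\times B=s+t$. If $s+t<n$, then $A-g(B)$ is a null set for every $g$. If $s+t>n$, then Eilenberg's inequality for $\pi_g$, see \cite{M3}, gives $\dim A\cap(g(B)+z)\le s+t-n$ for every $g$ and almost all $z$.
\end{ex}

The next example shows why the dimension estimate alone does not rule out collinear fibres.

\begin{ex}
Let $A\subset V$ and $B\subset V'$, where $V$ and $V'$ are subspaces with $\dim V+\dim V'=n+1$. Then $\dim A+\dim B$ can take any value in $(n,n+1]$. Yet for almost all $g$, every intersection $A\cap(g(B)+z)$ lies on a line.
\end{ex}

\section{Concluding remarks}

The proof gives no explicit value for $\e$. The sharp size of the exceptional set, which is asked for in \cite{M4}, remains open. An example in that paper shows that for $n\ge3$ the exceptional set can contain $O(n-1)$ even when $\dim A=\dim B=n$.

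The idea that nearly extremal families of lines are plany goes back to Katz, \L aba and Tao \cite{KLT}. Magnifying a tube in a regular set to expose a more rigid configuration, as in Step 2, is a device used there and by Orponen and Shmerkin \cite{OS}.

The intersection problem has long been studied together with Falconer's distance problem, since the $L^2$ approach to both leads to spherical averages of Fourier transforms. A proof of Falconer's conjecture was recently announced in \cite{O}. It is not used here.

\begin{thebibliography}{PST}
\bibitem[BD]{BD} J. Bourgain and C. Demeter, Decouplings for curves and hypersurfaces with nonzero Gaussian curvature, J. Anal. Math. 133 (2017), 279--311.
\bibitem[GO]{GO} S. Guo and C. Oh, Remarks on Wolff's inequality for hypersurfaces, arXiv:1602.05861.
\bibitem[Ha]{Ha} J. Hawkes, Trees generated by a simple branching process, J. London Math. Soc. 24 (1981), 373--384.
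\bibitem[H]{H} E. Hrushovski, On pseudo-finite dimensions, Notre Dame J. Form. Log. 54 (2013), 463--495.
\bibitem[K]{K} J.-P. Kahane, Sur la dimension des intersections, in Aspects of Mathematics and its Applications, North-Holland, 1986, 419--430.
\bibitem[KLT]{KLT} N. H. Katz, I. \L aba and T. Tao, An improved bound on the Minkowski dimension of Besicovitch sets in $\R^3$, Ann. of Math. 152 (2000), 383--446.
\bibitem[LS]{LS} N. Lutz and D. M. Stull, Projection theorems using effective dimension, Inform. and Comput. 297 (2024).
\bibitem[M1]{M1} P. Mattila, Hausdorff dimension and capacities of intersections of sets in $n$-space, Acta Math. 152 (1984), 77--105.
\bibitem[M2]{M2} P. Mattila, On the Hausdorff dimension and capacities of intersections, Mathematika 32 (1985), 213--217.
\bibitem[M3]{M3} P. Mattila, Geometry of Sets and Measures in Euclidean Spaces, Cambridge University Press, 1995.
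\bibitem[M4]{M4} P. Mattila, Exceptional set estimates for the Hausdorff dimension of intersections, arXiv:1606.09154.
\bibitem[M5]{M5} P. Mattila, Hausdorff dimension and projections related to intersections, arXiv:2005.04947.
\bibitem[M6]{M6} P. Mattila, A survey on the Hausdorff dimension of intersections, arXiv:2301.13478.
\bibitem[M7]{M7} P. Mattila, Hausdorff dimension of plane sections and general intersections, arXiv:2310.07538.
\bibitem[O]{O} OpenAI, The Falconer distance conjecture in all dimensions, preprint, 2026.
\bibitem[OS]{OS} T. Orponen and P. Shmerkin, On the Hausdorff dimension of Furstenberg sets and orthogonal projections in the plane, Duke Math. J. 172 (2023), 3559--3632.
\bibitem[PST]{PST} T. Pham, C.-Y. Shen and D. T. Tran, On Mattila's intersection problem in the plane: sharp dimension and positive measure of rotated difference sets, arXiv:2610.16114.
\bibitem[R]{R} K. Ren, Discretized radial projections in $\R^d$, arXiv:2309.04097.
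\bibitem[WZ]{WZ} H. Wang and J. Zahl, Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions, arXiv:2502.17655.
\end{thebibliography}
\end{document}
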